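\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage{enumitem}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\mE}{\mathbf{E}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Con}{\mathrm{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cl}{\mathscr{C}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
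\newcommand{\sD}{\mathsf{D}}
\newcommand{\pl}{\parallel}
\newcommand{\LO}{L^{O(1)}}
\newcommand{\Cov}{\operatorname{Cov}}

\title[Directed landscape limit on the percolation cluster]{Directed landscape limit of random walk on the supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K37, 60K35. Secondary 60H15, 60G70.}
\keywords{Kardar--Parisi--Zhang equation, directed landscape, percolation, stochastic homogenization, extreme value theory.}

\begin{document}

\begin{abstract}
We study the far tail of the heat kernel of the random walk on the infinite cluster of supercritical bond percolation on $\Z^2$. For displacements between $t^{5/6-\cc}$ and $t^{5/6+\cc}$, with a small $\cc>0$, we couple the cluster to a white noise. Under the coupling the quenched heat kernel equals the Green function of the multiplicative stochastic heat equation, up to deterministic factors and a polynomially small relative error. In the part of this window beyond $t^{5/6}$, the logarithm of the heat kernel converges to the directed landscape, and in particular has GUE Tracy--Widom fluctuations. The medium is frozen, the walk is reversible, and no parameter of the model is tuned. As a corollary, the rightmost of $N$ walkers on the cluster passes from Gumbel-plus-KPZ to GOE Tracy--Widom fluctuations as time decreases through the scale $(\log N)^{3/2}$.
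\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
A typical particle diffusing in a random medium feels only averaged properties of the medium. The few particles that travel unusually far feel much more, and their statistics are expected to belong to the Kardar--Parisi--Zhang (KPZ) universality class.

Most of what is known concerns one-dimensional media that are resampled independently in time. Barraquand and Corwin \cite{BC17} found Tracy--Widom fluctuations in the large deviations of a solvable model of this kind, and Barraquand and Rychnovsky \cite{BR20} did so for uniform sticky Brownian motions. It was predicted in \cite{LDT17,BLD20} that the KPZ equation describes the tail at distance $t^{3/4}$. Das, Drillick and Parekh \cite{DDP23} proved this for all non-degenerate Howitt--Warren flows. Their theorem was extended to discrete walks in \cite{DDP24}, and there are now analogues for the averaging process \cite{DPS26} and for planar media \cite{DHP26}. The authors of \cite{DDP23} expect Tracy--Widom statistics everywhere beyond the crossover. Outside the solvable cases, published results of that type either let the law of the environment depend on $t$ \cite{OPR22}, as for weakly disordered polymers \cite{KQ18,Ran23}, or let the direction approach a lattice axis \cite{GRSZ26}.

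The larger question behind this program is whether KPZ statistics govern extreme diffusion in disordered media generally. Many such media do not change in time at all. In this paper we treat the standard model of a frozen medium, the supercritical percolation cluster in the plane. Here the walk is reversible and has no drift. It satisfies Gaussian heat kernel bounds \cite{Bar04}, a quenched invariance principle \cite{BB07,MP07}, a local limit theorem \cite{BH09} with a nearly optimal rate \cite{DG21}, and a quenched large deviation principle \cite{Kub12}. We know of no published result on the fluctuations of its heat kernel between the diffusive and the ballistic scale. The nearest is \cite{KV19}, which obtains the Tracy--Widom law for a planar Schr\"odinger operator built from the solvable log-gamma weights.

We show that the whole Gaussian--KPZ--Tracy--Widom crossover takes place at displacement $t^{5/6}$. We then go past the crossover by a power of $t$, and identify the full scaling limit there as the directed landscape of \cite{DOV22}. The power is small. We do not reach displacements of order $t$, and Tracy--Widom universality at a fixed velocity is not proved here, either for this model or for Howitt--Warren flows.

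\subsection{The model: random walk on the infinite cluster}
Fix $\mathfrak p\in(\frac12,1)$ and declare each edge of $\Z^2$ open with probability $\mathfrak p$, independently. Let $\cl$ be the infinite cluster, and set
\[
\theta:=\Pr(0\in\cl),\qquad \rho(x):=\theta^{-1}\ind_{\{x\in\cl\}}.
\]
The walk $X$ jumps along each open edge at a constant rate $\mathfrak r$. We choose $\mathfrak r=\mathfrak r(\mathfrak p)$ so that the scaling limit of $X$ on $\cl$ is a standard planar Brownian motion. We write $\mP_x,\mE_x$ for the quenched law and $p_t(x,y):=\mP_x(X_t=y)$ for the heat kernel, which is symmetric. For $x\in\R^2$, let $[x]$ be a nearest point of $\cl$. The centered Gaussian densities with variance $u$ per coordinate on $\R$ and on $\R^2$ are $\gamma_u$ and $g_u$.

The limit is described by the stochastic heat equation
\begin{equation}\label{she}\tag{SHE}
\partial_r\cZ=\tfrac12\partial_b^2\cZ+\sigma^{1/2}\cZ\xi ,
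\end{equation}
where $\xi$ is space-time white noise. We write $\cZ^\sigma(r,a;r',b)$ for its Green function from $(r,a)$ to $(r',b)$. Its logarithm is the narrow wedge solution of the KPZ equation. Jointly in all the variables, $\cZ^\sigma(r,a;r',b)$ has the law of $\sigma\cZ^1(\sigma^2r,\sigma a;\sigma^2r',\sigma b)$.

\subsection{Main results}
The cluster enters the limit through one constant, which measures how much the local diffusivity varies in space. For a unit vector $e$ and $u\ge1$, let
\begin{equation}\label{e:M}
M_u(x):=\rho(x)\Big(u^{-1}\mE_x\big[(e\cdot(X_u-x))^2\big]-1\Big).
\end{equation}

\begin{prop}[Noise strength]\label{p:V}
The limit $\cV(e):=\lim_{k\to\infty}\sum_{x\in\Z^2}\Cov(M_{2^k}(0),M_{2^k}(x))$ exists. It is bounded above and below by positive constants that depend only on $\mathfrak p$.
\end{prop}

Given a time $t$ and a velocity $v\in\R^2\setminus\{0\}$, put $e:=v/|v|$ and let $e^\perp$ be its rotation by $\pi/2$. Write $x_\pl:=x\cdot e$ and $x_\perp:=x\cdot e^\perp$, and set
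\begin{equation}\label{e:sigma}
\sigma:=\tfrac14\cV(e)|v|^3,\qquad T:=\sigma^2t.
\end{equation}
Thus $T$ is of order one exactly when $|vt|$ is of order $t^{5/6}$. All of our limit theorems come from the following coupling.

\begin{thm}[Strong approximation]\label{t:main}
There exist $\cc,\Con>0$, depending only on $\mathfrak p$, with the following property. Let $t\ge \Con$ and
\begin{equation}\label{e:window}
t^{-1/6-\cc}\le|v|\le t^{-1/6+\cc}.
\end{equation}
Then there are deterministic $I\in\R$ and $\lambda\in\R^2$ with
\[
\big|I-\tfrac12|v|^2\big|\le|v|^{5/2},\qquad|\lambda-v|\le|v|^{3/2},
\]
an integer $n\ge t^{2\cc}$, and a coupling of $\cl$ with $\cZ^\sigma$, such that the following holds with probability at least $1-\Con t^{-1}$. Put $t_i:=it/n$ for $0\le i\le n$. Whenever $u:=t_j-t_i\ge t^{1-\cc}$ and $x,y\in\R^2$ satisfy $|x-vt_i|\le t^{1/2+4\cc}$ and $|y-vt_j|\le t^{1/2+4\cc}$, there are points $x',y'\in\cl$ within distance $t^{1/15}$ of $x,y$ respectively. For all such points,
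\begin{equation}\label{e:main}
\theta\,p_u(x',y')=\big(1+O(t^{-1/80})\big)\,e^{-uI-\lambda\cdot(y-x-uv)}\,\gamma_u(y_\pl-x_\pl-u|v|)\,\cZ^\sigma(t_i,x_\perp;t_j,y_\perp).
\end{equation}
\end{thm}

In the statements below, $t\to\infty$ and $v=v(t)$ satisfies \eqref{e:window}.

\begin{thm}[The crossover]\label{t:cross}
Let $\mathfrak h_t:=\log\big(2\pi t\,\theta\,p_t([0],[vt])\big)+tI$.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item If $T\to0$, then $(\pi T/4)^{-1/4}\,\mathfrak h_t$ converges in law to a standard Gaussian.
\item If $T\to T_0\in(0,\infty)$, then $\mathfrak h_t$ converges in law to $\log\big(\cZ^1(0,0;T_0,0)/\gamma_{T_0}(0)\big)$.
\item If $T\to\infty$, then $(2/T)^{1/3}(\mathfrak h_t+T/24)$ converges in law to the GUE Tracy--Widom distribution.
\end{enumerate}
\end{thm}

For $0\le r<r'\le1$ and $a,b\in\R$, take $i=\lfloor nr\rfloor$, $j=\lfloor nr'\rfloor$, $u=t_j-t_i$, and
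\[
x=vt_i+2^{1/3}T^{2/3}\sigma^{-1}a\,e^\perp,\qquad y=vt_j+2^{1/3}T^{2/3}\sigma^{-1}b\,e^\perp .
\]
Define
\[
\mathcal L_t(a,r;b,r'):=\Big(\frac2T\Big)^{1/3}\Big[\log\Big(\frac{\sqrt{2\pi u}}{\sigma}\,\theta\,p_u([x],[y])\Big)+uI+\lambda\cdot(y-x-uv)+\frac{\sigma^2u}{24}\Big].
\]

\begin{thm}[Directed landscape]\label{t:DL}
If $T\to\infty$, then $\mathcal L_t$ converges in law to the directed landscape, uniformly on compact subsets of $\{(a,r;b,r'):0\le r<r'\le1\}$. In particular $b\mapsto\mathcal L_t(0,0;b,1)$ converges to the parabolic Airy$_2$ process.
\end{thm}

\begin{rk}
Theorems \ref{t:cross}(c) and \ref{t:DL} apply to $|vt|=t^\alpha$ for every $\alpha\in(\frac56,\frac56+\cc]$, in every direction and for every $\mathfrak p\in(\frac12,1)$. The fluctuations of $\log p_t$ are then of order $t^{2\alpha-5/3}$. The constants $I$ and $\lambda$ are constructed in Section \ref{s:avg} from an averaged kernel, and we have no closed formula for them. The value of $\cc$ depends on a non-explicit exponent in \cite{DG21}.
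\end{rk}

\subsubsection{Connection to extreme value theory}
Let $X^1,\dots,X^N$ be walks started from $[0]$ that are independent given $\cl$. Take $v$ along the positive first coordinate axis, and set
\[
N:=\big\lceil|v|\sqrt{2\pi t}\,e^{tI}\big\rceil,\qquad\mathfrak m_t:=|v|\Big(\max_{k\le N}X^k_t\cdot e_1-|v|t\Big).
\]
Then $\log N\sim\frac12|v|^2t$, so that $T$ is of order $(\log N)^3/t^2$.

\begin{thm}\label{t:max}
The following limits hold under the joint law of the cluster and the walks.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item If $T\to T_0\in(0,\infty)$, then $\mathfrak m_t$ converges in law to $\mathcal G+\log\int_\R\cZ^1(0,0;T_0,b)\,db$, where $\mathcal G$ is an independent standard Gumbel variable.
\item If $T\to\infty$, then $2T^{-1/3}(\mathfrak m_t+T/24)$ converges in law to the GOE Tracy--Widom distribution.
\end{enumerate}
\end{thm}

Part (a) is the counterpart of the theorem on the maximum of sticky Brownian motions in \cite{DDP23}. The timescale $(\log N)^2$ found there becomes $(\log N)^{3/2}$ on the cluster.

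\subsection{Issues with existing techniques}
Three features of the problem prevent a direct use of the known routes to the KPZ equation.
\begin{enumerate}[leftmargin=20pt]
\item The martingale problem of \cite{DDP23} relies on fresh randomness at each instant. Our walk is recurrent and revisits its environment, so time provides no useful filtration.
\item The polynomial chaos method of \cite{AKQ14} expands around a walk without disorder. Removing an edge is a perturbation of order one, and the strength of the limiting noise is a homogenized quantity. It is a relative of the variance of the effective conductance \cite{BSW14} and of the fluctuation tensor of \cite{DGO20}.
\item A weak limit at fixed $T$ says nothing about $T$ as large as a power of $t$. For such $T$ the second moment of $\cZ^1$ is exponentially large, and an $L^2$ comparison over the whole time interval is useless.
\end{enumerate}

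\subsection{Proof idea}
Throughout, $\e:=|v|$.

\subsubsection{The exponent}
Tilting the walk by $e^{v\cdot X}$ gives it velocity $v$ and a weight that grows at rate $\frac12\e^2$ times the local diffusivity. The walk therefore feels the potential $\frac12\e^2M$, which on large scales is a planar white noise of variance $\frac14\cV\e^4$. Since it crosses this static noise at speed $\e$, it sees a space-time white noise of variance $\frac14\cV\e^3=\sigma$.

\subsubsection{A renewal decomposition}
We cut time into steps slightly longer than $\e^{-2}$, over which the tilted walk is already directed. By the theorem of Dario and Gu \cite{DG21}, the kernel of one step is Gaussian up to a relative error of almost $\e$. We write it as a Gaussian plus an error, and cut the resulting expansion in the middle of each Gaussian step. The pieces then depend on disjoint slabs of the plane, so position supplies the filtration that time does not. This is in the spirit of the renewal decomposition of stretched polymers \cite{IV12} and of Bourgain's series for averaged Green functions \cite{Bou18}.

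\subsubsection{Comparison and iteration}
We compare the expansion with \eqref{she} only over blocks of time whose length, in the units of $T$, is a tiny power of $\e$. On such a block the comparison is a contraction in $L^q$, and its error is almost $\e^{1/8}$, a fixed power. This gives a relative error that is uniform in the endpoints. Relative errors between positive kernels simply add under composition, so we can chain polynomially many blocks.

\subsection*{Organization}
Section \ref{s:local} constructs the local model and its renewal decomposition. Section \ref{s:avg} proves a local limit theorem for its mean. Section \ref{s:noise} proves Proposition \ref{p:V} and computes the variance of the noise in the local model. Section \ref{s:block} compares one block with \eqref{she}. Theorems \ref{t:main}, \ref{t:cross} and \ref{t:DL} are proved in Section \ref{s:proof}, and Theorem \ref{t:max} in Section \ref{s:max}.

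\subsection*{Notation and Conventions}
The constants $\Con,c>0$ may change from line to line. They may depend on $\mathfrak p$ and on the exponent $\eta$ fixed below, but not on $t$ or $v$, and $t$ is always taken large. A quantity is \emph{negligible} if it is $O(\e^A)$ for every $A$. We write $\|\cdot\|_q$ for the $L^q(\Pr)$ norm and $B(x,r)$ for a Euclidean ball. Kernels on $\Z^2$ are multiplied as matrices. A function $H$ of a displacement is identified with the kernel $H(y-x)$, and $\rho$ with a diagonal matrix. By Poisson summation, a Gaussian density of variance $u\ge1$ has lattice sum $1+O(e^{-cu})$. We use the Chapman--Kolmogorov identity for Gaussians on $\Z^2$ with this error understood.

\section{Heat kernel estimates and the local model}\label{s:local}

In this section we replace the tilted heat kernel by a kernel with finite range of dependence, and decompose its powers into independent pieces. The estimates we import are listed in Section \ref{s:inputs}.

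\subsection{Inputs and scales}\label{s:inputs}
In any configuration, and for $|\mu|\le1$, Davies' bound \cite{Dav93} states that
\begin{equation}\label{e:davies}
p_u(x,y)\le\exp\big(-\mu\cdot(y-x)+\Con u|\mu|^2\big).
\end{equation}
Summing over $y$, or integrating the rate of jumps out of a ball, gives for $u\ge1$ and $|\mu|\le\frac12$
\begin{equation}\label{e:exit}
\mE_x\big[e^{\mu\cdot(X_u-x)}\big]\le\Con u\,e^{\Con u|\mu|^2},\qquad\mP_x\big(X\text{ leaves }B(x,r)\text{ by time }u\big)\le\Con u^2e^{-r/(4\sqrt u)}.
\end{equation}

\begin{thm}[{\cite[Theorem 1]{DG21}}]\label{t:DG}
For every $\eta>0$ there are $\Con,c_1>0$ and random variables $\mathcal T(x)$, with $\Pr(\mathcal T(x)\ge u)\le\Con\exp(-u^{c_1}/\Con)$, such that for $x,y\in\cl$ and $u\ge\mathcal T(x)$,
\begin{equation}\label{e:DG}
|\theta p_u(x,y)-g_u(y-x)|\le\Con u^{-3/2+\eta}\,e^{-100|y-x|/\sqrt u}.
\end{equation}
\end{thm}

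In \cite{DG21} the last factor is $e^{-|y-x|^2/(\Con u)}$, and $|y-x|$ is assumed to be at most a constant times $u$. For larger $|y-x|$, \eqref{e:DG} follows from \eqref{e:davies} after increasing $\mathcal T$ by a constant.

Let $\rho_r(x)$ be $\theta^{-1}$ times the indicator that $x$ is connected to the complement of $B(x,r)$. By \cite[Theorem 8.21]{Gri99},
\begin{equation}\label{e:finite}
\Pr(\rho_r(x)\ne\rho(x))\le\Con e^{-cr}.
\end{equation}
Split $\Z^2$ into $O(r^2)$ classes on each of which the variables $\rho_r(x)$ are independent. Hoeffding's inequality then shows that, for deterministic $f$ and all $q\ge2$,
\begin{equation}\label{e:hoeff}
\Big\|\sum_xf(x)\big(\rho_r(x)-\Ex\rho_r(x)\big)\Big\|_q\le\Con\sqrt q\;r\,\|f\|_{\ell^2}.
\end{equation}

We now fix the scales. Let $\eta>0$ be a small absolute constant, let $c_1$ be as in Theorem \ref{t:DG}, and put $\delta:=\min(\eta,c_1)/100$ and $\cc:=\delta/100$. Define
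\[
L:=\e^{-\eta},\qquad K:=\e^{-\delta},\qquad\beta:=\e L^3,\qquad n_1:=\lfloor\e^{-4}L^{-20}\rfloor .
\]
Note that $K^{100}\le L$ and $K\ge t^{14\cc}$. Choose an integer $n$ such that the step duration $s:=t/(nn_1)$ lies in $[K^4\e^{-2},2K^4\e^{-2}]$. Then $L^{19}\le n\le L^{20}$, and a block of $n_1$ steps has duration $t_1=t/n$. Finally set
\[
\ell:=\e s,\qquad R:=K\sqrt s\le\ell/K .
\]
A step of the tilted walk will have length about $\ell$, and will rarely deviate from $sv$ by more than $R$.

The symbol $\LO$ stands for a power of $L$ whose exponent is bounded by an absolute constant. We choose $\eta$ so small that every such power below is at most $\e^{-1/1000}$. For $m\ge1$ and $\kappa\ge0$ we write
\[
\sg_m(w):=g_{ms}(w-msv),\qquad\sg^\kappa_m(w):=g_{(1+\kappa)ms}(w-msv).
\]
For $\kappa\le\frac12$ and $d=|w-msv|/\sqrt{ms}$ we have $\sg_m(w)\le2e^{-\kappa d^2/4}\sg_m^\kappa(w)$. This lets $\sg^\kappa_m$ absorb powers of $d$ at the price of powers of $\kappa^{-1}$.

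\subsection{One step of the tilted walk}

\begin{lem}\label{l:step}
Fix $x\in\Z^2$. Outside an event of probability $e^{-K^6}$, we have $\rho=\rho_L$ on $B(x,t)$, and if $x\in\cl$ the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item $\mE_x[e^{\mu\cdot(X_u-x)-u|\mu|^2/2}]=1+O(\beta)$ for $|\mu|\le5\e$ and $\e^{-2}\le u\le s$.
\item $p_u(x,y)\le\Con e^{-|y-x|^2/(2s)}$ for $u\le s$ and $|y-x|\le5\ell$.
\item $\theta p_s(x,y)=(1+O(\beta/K))\,g_s(y-x)$ for $y\in\cl$ with $|y-x|\le2\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\beta_0:=\e L^2$. We may assume that $\mathcal T\le\e^{-2}/2$ and $\rho=\rho_L$ on $B(x,2t)$. By \eqref{e:hoeff} and a union bound over a polynomially fine net, we may also assume that
\begin{equation}\label{e:dens}
\sum_z\rho(z)g_r(z-a)=1+O(\beta_0)\qquad\text{for all }a\in B(x,t),\ r\in[\e^{-2}/4,\e^{-2}].
\end{equation}
By \eqref{e:exit}, trajectories that leave $B(x,t/2)$ by time $s$ have tilted weight at most $e^{-\sqrt t}$, and we disregard them.

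Write $u=mr$ with $r\in[\e^{-2}/2,\e^{-2}]$ and $m\le3K^4$. For $a,b\in\cl$ let
\[
h(a,b):=\theta p_r(a,b)e^{\mu\cdot(b-a)-r|\mu|^2/2},\qquad k_j(a,b):=g_{jr}(b-a-jr\mu).
\]
Since $|\mu|\sqrt r\le5$, \eqref{e:DG} gives $|h-k_1|(a,b)\le\Con\beta_0r^{-1}e^{-|b-a|/\sqrt r}$. With \eqref{e:dens}, the row sums of $h\rho$ are $1+O(\beta_0)$. Iterating $m$ times proves (a).

For (b), take $\mu=(y-x)/s$ and split $u$ into a multiple of $\e^{-2}$ and a remainder less than $\e^{-2}$. Use (a) on the first part and \eqref{e:davies} on the second. This gives $p_u(x,y)e^{\mu\cdot(y-x)}\le\Con e^{s|\mu|^2/2}$, which is (b).

For (c), take $u=s$ and $\mu=(y-x)/s$, and let $h_j:=h(\rho h)^{j-1}$. Then
\[
h_{j+1}-k_{j+1}=h\rho(h_j-k_j)+(h-k_1)\rho k_j+(k_1\rho k_j-k_{j+1}).
\]
The second term is $O(\beta_0/r)$ entrywise. So is the third, by \eqref{e:dens}, because $k_1(a,\cdot)k_j(\cdot,b)/k_{j+1}(a,b)$ is a Gaussian density of variance $rj/(j+1)$. Hence $|h_m-k_m|\le\Con m\beta_0/r$. Since $k_m(x,y)=(2\pi mr)^{-1}$, the relative error is at most $\Con m^2\beta_0\le\beta/K$.
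\end{proof}

Define the true one-step kernel and a truncated Gaussian by
\[
\sT(x,y):=\theta p_s(x,y)e^{v\cdot(y-x)-s\e^2/2},\qquad H(w):=g_{s/2}(w-\tfrac12sv)\ind_{\{|w-sv/2|\le R\}},\qquad G:=H^2 .
\]
Then $G\le(1+O(e^{-cs}))\sg_1$ everywhere, and $G(w)=(1+O(e^{-cK^2}))\sg_1(w)$ for $|w-sv|\le R$. Let $\sT^\circ(x,y)$ be defined like $\sT(x,y)$, but for the walk killed when it leaves the lens
\[
\{z:|z-x|<1.2\ell,\ |z-y|<1.2\ell\}.
\]
Put $\sD(x,y):=\sT^\circ(x,y)-G(y-x)$ if $|y-x-sv|\le R$ and this difference is at most $\beta G(y-x)$ in absolute value. Put $\sD(x,y):=0$ otherwise. The \emph{local kernel} is $\sS:=G+\sD$. It is nonnegative, and $|\sD|\le\beta G$ in every configuration.

\begin{lem}\label{l:local}
Fix $x\in\Z^2$. Outside an event of probability $e^{-K^5}$, if $x\in\cl$ then
\[
\sum_{y\in\cl}|\sT(x,y)-\sS(x,y)|\,e^{|y-x-sv|/\sqrt s}\le e^{-cK^2}.
\]
\end{lem}

\begin{proof}
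Assume the conclusions of Lemma \ref{l:step} at all points of $B(x,3\ell)$. For the terms with $|y-x-sv|>R$, apply Chernoff's bound and Lemma \ref{l:step}(a) with $\mu=v\pm(K/2+\sqrt2)s^{-1/2}e_i$, $i=1,2$. This shows that $\sT$ contributes at most $e^{-cK^2}$. The same is true of $\sS$, which equals $G$ there.

Now let $|y-x-sv|\le R$. A trajectory from $x$ to $y$ that leaves the lens does so along an edge at distance $1.2\ell+O(1)$ from $x$ or from $y$. Integrate over the time and place of this jump, and apply Lemma \ref{l:step}(b) at $x$ or at $y$. The total probability is at most $t^{\Con}e^{-0.71\ell^2/s}$. The tilt is at most $e^{0.51\ell^2/s}$, and $\ell^2/s\ge K^4$. Hence $0\le\sT-\sT^\circ\le e^{-K^4/10}$. As $G(y-x)\ge cs^{-1}e^{-K^2/2}$, Lemma \ref{l:step}(c) gives $|\sT^\circ-G|\le\beta G$. Thus $\sS(x,y)=\sT^\circ(x,y)$, and the lemma follows.
\end{proof}

\subsection{The renewal decomposition}
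Let $\sT_m:=\sT(\rho\sT)^{m-1}$ and $\sS_m:=\sS(\rho_L\sS)^{m-1}$. For $x,y\in\cl$,
\[
\sT_m(x,y)=\theta p_{ms}(x,y)\,e^{v\cdot(y-x)-ms\e^2/2}.
\]
Define
\[
Q_k:=H\rho_L(\sD\rho_L)^{k-1}H,\qquad Y_m:=\sum_{j\ge1}\ \sum_{k_1+\dots+k_j=m}Q_{k_1}\cdots Q_{k_j},\qquad Y_0:=\mathrm{Id}.
\]
In $\sS_m$, replace the first and last factors $\sS$ by $G$, at a relative cost $O(\beta)$. Expand each remaining factor as $H^2+\sD$, and cut between the two factors of each $H^2$. This gives, entrywise,
\begin{equation}\label{e:SY}
\sS_m=(1+O(\beta))\,HY_{m-1}H,\qquad m\ge1.
\end{equation}

The pieces $Q_k$ are translation covariant. Write $\bar Q_k:=\Ex Q_k$ and $U_k:=Q_k-\bar Q_k$. We use two properties.
\begin{enumerate}[label=(Q\arabic*),leftmargin=32pt]
\item $Q_k(z,z')$ vanishes unless $|z'-z-ksv|\le2kR$. It depends only on edges in $B(z,3k\ell)$ whose longitudinal coordinate lies in $(z_\pl+\ell/4,\,z'_\pl-\ell/4)$.
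\item For $k\ge2$ we have $|Q_k|\le(\Con\beta)^{k-1}\sg_k$. For every $q$ we have $\|U_1(z,z')\|_q\le\Con_q\beta\,\sg_1(z'-z)$.
\end{enumerate}
For (Q1), each factor $H$ advances the longitudinal coordinate by $\ell/2+O(R)$, while $\sD(x,y)$ depends only on edges with longitudinal coordinate in $(x_\pl-0.21\ell,\,y_\pl+0.21\ell)$. The first bound in (Q2) follows from $|\sD|\le\beta G$. The second follows from \eqref{e:hoeff}, since $\|H(\cdot-z)H(z'-\cdot)\|_{\ell^2}\le\Con s^{-1/2}\sg_1(z'-z)$.

By (Q1), the factors in each term of $Y_m$ are independent. So $A_m:=\Ex Y_m$ is obtained from $Y_m$ by replacing each $Q_k$ by $\bar Q_k$. Splitting according to the last factor in which $U_k$ is selected gives the mild equation
\begin{equation}\label{e:mild}
Y_m=A_m+\sum_{j\ge0,\ k\ge1,\ j+k\le m}Y_j\,U_k\,A_{m-j-k}.
\end{equation}

\section{The averaged kernel}\label{s:avg}

The kernel $A_m$ is a small signed perturbation of a Gaussian random walk. Over $\e^{-4}$ steps the perturbation changes the mass and the mean substantially. In this section we remove both effects by a deterministic normalization, which produces the constants $I$ and $\lambda$.

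\begin{prop}\label{p:llt}
There are $\alpha_0\in\R^2$ and $\psi_0\in\R$, both $O(\beta)$, with the following property. Let $\tilde A_m(w):=A_m(w)\exp(\alpha_0\cdot(w-msv)/\sqrt s-m\psi_0)$, and let $\kappa\in[K^{-2}/2,K^{-2}]$. Then
\[
|\tilde A_m|\le\Con\sg_m^\kappa\quad(m\ge1),\qquad|\tilde A_m-\sg_m|\le\LO\e\,\sg_m^\kappa\quad(m\ge\e^{-1/2}).
\]
If $v$ is parallel to $e_1$, then so is $\alpha_0$.
\end{prop}

\begin{proof}
Write $w-msv=m\sqrt s\,\chi$ and $d^2:=m|\chi|^2$.

\smallskip
\noindent\textbf{Step 1.} By (Q2) and \eqref{e:finite}, $|A_m|\le(1+\Con\beta)^m\sg_m$. So for any $\alpha_0,\psi_0=O(\beta)$,
\[
|\tilde A_m(w)|\le\exp\big(\Con\beta m(1+|\chi|)\big)\sg_m(w).
\]
If $m<\e^{-1/2}$, the prefactor is at most $\Con e^{\Con\beta d^2}$, and the first bound follows. If $|\chi|>1$, then $d^2\ge m$ and the prefactor is again at most $e^{\Con\beta d^2}$. In that case $|\tilde A_m|$ and $\sg_m$ are both at most $\Con e^{-\kappa m/8}\sg^\kappa_m$, which gives both bounds. It remains to treat $m\ge\e^{-1/2}$ and $|\chi|\le1$.

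\smallskip
\noindent\textbf{Step 2.} For $\alpha\in\mathbb C^2$ let
\[
f_k(\alpha):=\sum_w\bar Q_k(w)e^{\alpha\cdot(w-ksv)/\sqrt s},\qquad a_m(\alpha):=\sum_wA_m(w)e^{\alpha\cdot(w-msv)/\sqrt s}.
\]
Then $a_0=1$ and $a_m=\sum_{k\le m}f_ka_{m-k}$. For $|\operatorname{Re}\alpha|\le4$ and $|\operatorname{Im}\alpha|_\infty\le\pi\sqrt s$, Poisson summation and (Q2) give
\[
f_1(\alpha)=e^{\alpha\cdot\alpha/2}+O(\beta),\qquad|f_k(\alpha)|\le(\Con\beta)^{k-1}\quad(k\ge2).
\]
Let $|\alpha|\le4$. By Rouch\'e's theorem, $z-f_1-\sum_{k\ge2}f_kz^{1-k}$ has exactly one zero in $|z|\ge\beta^{1/2}$. It is analytic in $\alpha$ and has the form $e^{\psi(\alpha)}$, with $\psi(\alpha)=\alpha\cdot\alpha/2+O(\beta)$. Now
\[
a_m=\frac1{2\pi i}\oint\frac{z^m\,dz}{z-f_1-\sum_{k\ge2}f_kz^{1-k}}
\]
over a large circle. Moving the contour to $|z|=\beta^{1/2}$ gives
\begin{equation}\label{e:am}
a_m(\alpha)=(1+O(\beta))e^{m\psi(\alpha)}+O(\beta^{m/2}).
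\end{equation}
If instead $|\operatorname{Re}\alpha|\le2$ and $|\operatorname{Im}\alpha|\ge2$, induction on the recursion gives $|a_m(\alpha)|\le\exp(m|\operatorname{Re}\alpha|^2/2-m)$.

By Cauchy's estimates, $\psi$ has a unique real critical point $\alpha_0$ in the unit ball, and $\alpha_0=O(\beta)$. Put $\psi_0:=\psi(\alpha_0)$. Then
\[
\psi(\alpha_0+\alpha)-\psi_0=\tfrac12\alpha\cdot\alpha+O(\beta|\alpha|^2),\qquad|\alpha|\le3.
\]
When $v$ is parallel to $e_1$, the construction is invariant under reflection in the first axis. Uniqueness then forces $\alpha_0$ to be parallel to $e_1$.

\smallskip
\noindent\textbf{Step 3.} Fourier inversion gives
\[
\tilde A_m(w)=\frac1{4\pi^2s}\int_{|\omega|_\infty\le\pi\sqrt s}a_m(\alpha_0+\chi+i\omega)\,e^{-m\psi_0-m(\chi+i\omega)\cdot\chi}\,d\omega .
\]
The region $|\omega|\ge2$ and the last term of \eqref{e:am} contribute at most $e^{-m/2}e^{-d^2/2}$. On $|\omega|\le2$ the remaining integrand is
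\[
(1+O(\beta))\exp\Big(-\tfrac12d^2-\tfrac12m|\omega|^2+O\big(\beta d^2+\beta m|\omega|^2\big)\Big).
\]
Therefore $|\tilde A_m(w)-\sg_m(w)|\le\Con\beta(1+d^2)e^{\Con\beta d^2}\sg_m(w)\le\Con\beta\kappa^{-1}\sg^\kappa_m(w)$.
\end{proof}

\noindent\textbf{Normalization.} From now on we multiply every kernel of duration $m$ steps by
\[
\exp\big(\alpha_0\cdot(y-x-msv)/\sqrt s-m\psi_0\big),
\]
counting $H$ as half a step, and we keep the same names. Properties (Q1) and (Q2), the identities \eqref{e:SY} and \eqref{e:mild}, and Lemma \ref{l:local} without its exponential weight all remain true. Also $\sum_wH(w)=1+O(\beta K)$. Set
\[
\lambda:=v+\alpha_0/\sqrt s,\qquad I:=\tfrac12\e^2-\psi_0/s .
\]
These satisfy the bounds in Theorem \ref{t:main}, and for $x,y\in\cl$ we now have
\begin{equation}\label{e:gauge}
\theta p_{ms}(x,y)=e^{-msI-\lambda\cdot(y-x-msv)}\,\sT_m(x,y).
\end{equation}

\section{The noise strength}\label{s:noise}

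The noise in the local model is carried by the stationary field
\[
\zeta(z):=\sum_{z'}(U_1+U_2)(z,z').
\]
In this section we prove Proposition \ref{p:V} and show that $\zeta$ has the variance predicted by $\cV$. Both facts follow from an approximate additivity in time that comes from reversibility.

\subsection{A seminorm on stationary fields}
For a stationary field $f$, that is, a function of the configuration evaluated at its translates, let
\[
\|f\|_*:=\limsup_{N\to\infty}\frac1N\Big\|\sum_{x\in[1,N]^2}\big(f(x)-\Ex f(x)\big)\Big\|_2 .
\]
Let $f^r(x)$ be the conditional expectation of $f(x)$ given the edges in $B(x,r)$. If $f=f^r$, the quantity under the $\limsup$ is at most $\Con r\|f(0)\|_2$ for every $N$. Telescoping gives, in general,
\begin{equation}\label{e:star}
\|f\|_*\le\Con r\|f(0)\|_2+\Con\sum_{k\ge0}2^kr\,\|f(0)-f^{2^kr}(0)\|_2 .
\end{equation}
Every field below is built from $\rho$ and from the walk up to some time $u$ with some tilt $\mu$. For such a field, \eqref{e:exit} and \eqref{e:finite} give
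\[
\|f(0)-f^r(0)\|_2\le\Con u^{\Con}\exp\big(\Con u|\mu|^2-cr/\sqrt u\big).
\]
So the sum in \eqref{e:star} is superpolynomially small in two cases: when $|\mu|\sqrt u\le4$ and $r=u^{1/2+\eta}$, and when $u\le s$, $|\mu|\le5\e$ and $r=L/\e$. The same bound shows that $\|f\|_*^2=\sum_x\Cov(f(0),f(x))$ for real $f$.

Write $f\equiv f'$ if $\|f-f'\|_*=0$. Each of our fields is equivalent to its translates, since the difference of the two sums over a box is a boundary term of variance $O(N)$. Summing over displacements, we see that \emph{the row sums and the column sums of a translation covariant kernel of this type are equivalent.}

For $\mu=we$ with $w\in\mathbb C$, define
\[
F_{u,\mu}(x):=\rho(x)\Big(\mE_x\big[e^{\mu\cdot(X_u-x)-uw^2/2}\big]-1\Big).
\]
Let $k(x,y):=\rho(x)p_u(x,y)e^{\mu\cdot(y-x)-uw^2/2}$. Since $p_u$ is symmetric, comparing the row and column sums of $k(x,y)$, and then of $k(x,y)\theta F_{u',\mu}(y)$, gives
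\begin{equation}\label{e:add}
F_{u,\mu}\equiv F_{u,-\mu},\qquad F_{u+u',\mu}\equiv F_{u,\mu}+F_{u',\mu}+\theta F_{u,-\mu}F_{u',\mu}.
\end{equation}
The same argument applies to each Taylor coefficient in $w$.

For $|w|\sqrt u\le2$ we have
\begin{equation}\label{e:F}
\|F_{u,\mu}(0)\|_4\le\Con u^{-1/2+\eta}.
\end{equation}
Indeed, on $\{\mathcal T(0)\le u\}$ we replace $\theta p_u$ by $g_u$ using \eqref{e:DG}, and then remove $\rho$ using \eqref{e:finite} and \eqref{e:hoeff} with $r=u^\eta$. On the complement we use \eqref{e:exit}. The expansion of $F_{u,\mu}$ starts with $w\,m_u+\frac12w^2uM_u$, where
\[
m_u(x):=\rho(x)\,\mE_x[e\cdot(X_u-x)].
\]
By Cauchy's estimates, $\|m_u(0)\|_4\le\Con u^\eta$ and $\|M_u(0)\|_4\le\Con u^{-1/2+\eta}$.

\subsection{Proof of Proposition \ref{p:V}}
\noindent\textbf{Step 1: existence.} The coefficient of $w^2$ in \eqref{e:add}, with $u'=u$, gives $M_{2u}\equiv M_u-\theta m_u^2/u$. By \eqref{e:star}, $\|M_{2u}-M_u\|_*\le\Con u^{-1/2+3\eta}$. Hence the limit $\cV$ exists and is bounded uniformly in $e$. Moreover,
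\begin{equation}\label{e:rate}
\|M_u\|_*=\cV^{1/2}+O(u^{-1/2+3\eta})\qquad\text{for }u=2^k.
\end{equation}

\smallskip
\noindent\textbf{Step 2: positivity.} The idea is that a dangling edge adds mass to the cluster without changing its conductivity. Fix neighbors $b,y$. Let $\mathcal E$ be the event that the four edges at $b$ are closed. Let $\mathcal E'$ be the event that $by$ is open and the other three are closed. Couple the two conditional laws by opening $by$, and use primes for the new configuration. We claim that
\begin{equation}\label{e:dangle}
\Ex\Big[\sum_x\big(M'_u(x)-M_u(x)\big)\,\Big|\,\mathcal E\Big]=-\theta^{-1}\Pr(y\in\cl\mid\mathcal E)+O(u^{-1/2+2\eta}).
\end{equation}
The sum converges absolutely in $L^1$ by \eqref{e:exit}. It vanishes if $y\notin\cl$.

Suppose that $y\in\cl$, so that $\cl'=\cl\cup\{b\}$. Write $\nabla\varphi:=\varphi(b)-\varphi(y)$ and $\varphi_r(x):=\mE_x[e\cdot X_r]$. Duhamel's formula reads
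\[
p'_u(x,z)-p_u(x,z)=-\mathfrak r\int_0^u\nabla p'_r(x,\cdot)\,\nabla p_{u-r}(\cdot,z)\,dr .
\]
Multiply by $(e\cdot(z-x))^2$ and sum over $x$ and $z$. Each gradient has total mass zero, so only the cross term survives, and
\[
\theta\sum_x\big(M'_u(x)-M_u(x)\big)=-1+\frac{2\mathfrak r}u\int_0^u\nabla\varphi'_r\,\nabla\varphi_{u-r}\,dr .
\]
Here $|\nabla\varphi_{u-r}|\le1+|m_{u-r}(y)|$, which has $L^2$ norm $O(u^\eta)$.

Since $b$ has only one open edge, $\mathfrak r\nabla\varphi'_r=-\partial_r\varphi'_r(b)=-\sum_zp'_r(b,z)\,\mathfrak d(z)$. Here $\mathfrak d$ is the generator applied to $z\mapsto e\cdot z$, and is bounded. Replacing $\theta p_r'$ by $g_r$ costs $O(r^{-1/2+\eta})$ in $L^2$, by \eqref{e:DG}. Summation by parts on $\cl'$ gives $\sum_{z\in\cl'}g_r(z-b)\mathfrak d(z)=O(r^{-1/2})$. These estimates hold under the conditional laws, which have bounded densities. The claim \eqref{e:dangle} follows.

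The edge sets at distinct vertices $b\in(2\Z)^2$ are disjoint. So the variance of $\sum_{x\in[1,N]^2}M_u(x)$ is at least the sum over these $b$ of the variance of its conditional expectation given the edges at $b$. This is the projection bound used by Wehr \cite{Weh97} for effective conductances. The probabilities $\Pr(\mathcal E)$, $\Pr(\mathcal E')$ and $\Pr(y\in\cl\mid\mathcal E)$ are positive. By \eqref{e:dangle}, for large $u$ each $b$ far enough inside the box contributes at least a constant $c(\mathfrak p)>0$. Hence $\cV\ge c(\mathfrak p)/4$. \qed

\subsection{The variance of the local noise}
Set $\omega:=\frac12\e^2\cV^{1/2}$. Then $\sigma=\omega^2/\e$.

\begin{prop}\label{p:zeta}
We have $\|\zeta\|_*=s\omega+O(\LO\e^{1/3})$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We show that $\|\zeta-F_{s,v}\|_*\le\LO\e$. Moving the factors $H$ between row and column sums shows that $\zeta$ is equivalent to $(\sum_wH(w))^2$ times the field
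\[
x\mapsto\rho_L(x)+\rho_L(x)\sum_y\sD(x,y)\rho_L(y).
\]
Both terms of this field have seminorm at most $\LO$. The normalization of Section \ref{s:avg} multiplies $\sD$ by $1+O(\beta K)$, and $\sum_wH(w)=1+O(\beta K)$. By \eqref{e:star}, we may drop both factors at a cost $\LO\e$. For the rest of this step the kernels are the unnormalized ones, and we write $\sD=\sS-G$.

By Lemma \ref{l:local} and \eqref{e:finite}, the field $\rho_L\cdot(\sS\rho_L)$ differs from $\rho\cdot(\sT\rho)=\rho+F_{s,v}$ by a field with negligible $L^2$ norm. On the exceptional event, the bound $\Con se^{\Con K^4}$ from \eqref{e:exit} is beaten by the probability $e^{-K^5}$. By \eqref{e:star} the difference is negligible in seminorm as well.

Let $\hat\rho:=\rho_L-\Ex\rho_L$, and let $H^\dagger$ be the transpose of $H$. Up to a negligible error,
\[
\rho_L\cdot(G\rho_L)\equiv2\rho_L+(H^\dagger\hat\rho)\cdot(H\hat\rho).
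\]
By \eqref{e:hoeff} the last product has $L^2$ norm at most $\Con L^2/s$, and hence seminorm at most $\LO\e$. Collecting terms, the multiples of the density cancel, as $1+1-2=0$. What is left is $F_{s,v}$.

\smallskip
\noindent\textbf{Step 2.} Let $u$ be the power of $2$ in $[\e^{-5/3},2\e^{-5/3})$. Write $s=u'+mu$ with $u'\in[u,2u)$, so that $m\le L\e^{-1/3}$. Iterating \eqref{e:add},
\[
F_{s,v}\equiv F_{u',v}+mF_{u,v}+\theta\sum_{i=0}^{m-1}F_{u,-v}F_{u'+iu,v}.
\]
For $r\in[u,s]$ we have $\|F_{r,\pm v}(0)\|_4\le\LO u^{-1/2}$. This follows from \eqref{e:F} if $r\le\e^{-2}$, and from Lemma \ref{l:step}(a) and \eqref{e:exit} otherwise. So each product in the sum has seminorm at most $\LO\e^{-1}u^{-1}\le\LO\e^{2/3}$.

For $r\in\{u,u'\}$, the first relation in \eqref{e:add} lets us replace $F_{r,v}$ by its even part in $v$. By \eqref{e:F} and Cauchy's estimates, this even part is $\frac12r\e^2M_r$ plus a remainder with $L^2$ norm at most $\Con(\e^2u)^2u^{-1/2+\eta}$. The seminorm of the remainder is at most $\LO\e^{2/3}$. Since $\|M_r\|_*\le\LO$ and $u\e^2\le2\e^{1/3}$, we obtain
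\[
\|F_{s,v}-\tfrac12s\e^2M_u\|_*\le\LO\e^{1/3}.
\]
The proposition now follows from \eqref{e:rate}.
\end{proof}

\section{Comparison with the stochastic heat equation on one block}\label{s:block}

In this section we build a white noise from $\zeta$, and show that $Y_m$ is close to the corresponding solution of \eqref{she} for $m\le n_1$. We fix $q:=10^4$.

\subsection{Facts about the stochastic heat equation}
Let $W$ be a white noise on $\R^2$. In the coordinates $(r,b)=(z_\pl/\e,z_\perp)$, the measure $\e^{-1/2}W(dz)$ is a space-time white noise. Let $\cZ=\cZ^\sigma$ be driven by it. For $x,y\in\R^2$ with $r_0:=(y_\pl-x_\pl)/\e>0$, set
\[
\cR(x,y):=\frac{\cZ(x_\pl/\e,x_\perp;y_\pl/\e,y_\perp)}{\gamma_{r_0}(y_\perp-x_\perp)}.
\]
The mild form of \eqref{she} is
\begin{equation}\label{e:mildR}
\cR(x,y)=1+\omega\int\cR(x,z)\,\pi(z)\,W(dz),\qquad\pi(z):=\frac1\e\,\gamma_{\varsigma}\Big(z_\perp-x_\perp-\frac r{r_0}(y_\perp-x_\perp)\Big).
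\end{equation}
Here $r=r(z):=(z_\pl-x_\pl)/\e$ ranges over $(0,r_0)$, and $\varsigma:=r(r_0-r)/r_0$.

We use the following standard facts; see \cite{BC95,AJRS22}. The Green function has a positive, jointly continuous version that satisfies the Chapman--Kolmogorov identity. The field $\cR$ has mean one, and its law is invariant under translations, shears and time reversal. If $\sigma^2r_0\le1$, then for every $q'\ge2$,
\begin{equation}\label{e:Rmom}
\|\cR(x,y)-1\|_{q'}\le\Con_{q'}(\sigma^2r_0)^{1/4}.
\end{equation}
Suppose further that one endpoint is moved by $(r_1,b_1)$ in the coordinates $(r,b)$, with $|r_1|\le r_0/2$. Then $\cR(x,y)$ changes in $L^{q'}$ by at most
\begin{equation}\label{e:holder}
\Con_{q'}\Big[\Big(\frac{|r_1|}{r_0}\Big)^{1/4}+\Big(\frac{|b_1-\vartheta r_1|}{\sqrt{r_0}}\Big)^{1/2}\Big],\qquad\vartheta:=\frac{y_\perp-x_\perp}{r_0}.
\end{equation}
This is the usual H\"older estimate at time one, transported by scaling and shear.

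\subsection{A martingale inequality and the coupling}

\begin{lem}\label{l:mart}
Consider independent random variables, each attached to a point of the plane. Tile the plane by congruent rectangles indexed by $b=(b_1,b_2)\in\Z^2$, with the column index $b_1$ increasing in the direction $e$. Let $k\ge1$. For each $b$, let $\mathcal X_b$ be a finite sum of products $\Phi V$ with two properties. The factor $\Phi$ depends only on variables in columns before $b_1$. The factor $V$ is centered, and depends only on variables in rectangles $b'$ with $0\le b_1'-b_1\le k$ and $|b_2'-b_2|\le k$. Then
\[
\Big\|\sum_b\mathcal X_b\Big\|_q\le\Con k^2\Big(\sum_b\|\mathcal X_b\|_q^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
It suffices to treat finite sums. Split the indices into residue classes modulo $2k+1$. Within a class, list them column by column. The variables behind the factors $V$ of $\mathcal X_b$ are independent of the factors $\Phi$ of $\mathcal X_b$ and of all earlier terms. So the terms are martingale differences. Apply the inequalities of Burkholder and Minkowski.
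\end{proof}

Call $\Phi_j(z)$ \emph{adapted} if it depends only on edges with longitudinal coordinate at most $z_\pl$, and on auxiliary variables independent of the percolation. Suppose that $V_j(z)$ is centered and depends only on edges in $B(z,3k\ell)$ with longitudinal coordinate above $z_\pl+\ell/4$. Lemma \ref{l:mart} with squares of side $\ell/10$, followed by Cauchy--Schwarz within each square, gives
\begin{equation}\label{e:mart}
\Big\|\sum_{z}\sum_j\Phi_j(z)V_j(z)\Big\|_q\le\Con k^2\ell\,\Big\|\sum_j\|\Phi_j(\cdot)\|_q\|V_j(\cdot)\|_q\Big\|_{\ell^2(\Z^2)}.
\end{equation}

Now set $u_1:=\e^{-5}$ and $u_2:=\e^{-11/2}$. Tile the plane by \emph{cells}, which are rectangles of length $\e u_1$ in the direction $e$ and width $\sqrt{u_1}$.

\begin{lem}\label{l:couple}
There is a white noise $W$ such that, for each cell $\mathsf c$, the restriction of $W$ to $\mathsf c$ is a function of the edges in $\mathsf c$ and of an independent auxiliary variable attached to $\mathsf c$, and
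\[
\Big\|\sum_{z\in\mathsf c}\zeta(z)-s\omega W(\mathsf c)\Big\|_q\le\LO\e^{1/4}|\mathsf c|^{1/2}.
\]
\end{lem}

\begin{proof}
By (Q2), $\|\zeta(z)\|_q\le\Con\beta$. By \eqref{e:mart}, the sum of $\zeta$ over any finite set $\Lambda\subset\Z^2$ has $L^q$ norm at most $\LO|\Lambda|^{1/2}$.

Pack $\mathsf c$ with lattice squares of side $N_0:=\lceil\e^{-2}\rceil$ that are at distance more than $20\ell$ from each other and from $\partial\mathsf c$. We can do this leaving a fraction at most $\LO\e^{1/2}$ of the cell uncovered. The uncovered part contributes at most the stated error.

The sums over the squares are independent, centered, and determined by the edges in $\mathsf c$. Each has $L^q$ norm at most $\LO N_0$ and variance $N_0^2(\|\zeta\|_*^2+O(\LO\e))$. Sakhanenko's theorem \cite{Sak85} states that a sum of independent centered variables $\mathcal Y_i$ can be coupled to a centered Gaussian of the same variance with $L^q$ error at most $\Con_q(\sum_i\|\mathcal Y_i\|_q^q)^{1/q}$. There are of order $\e^{-5/2}$ squares, so this error is at most $\LO\e^{1/2}|\mathsf c|^{1/2}$. By Proposition \ref{p:zeta}, the Gaussian has standard deviation $(s\omega+O(\LO\e^{1/3}))|\mathsf c|^{1/2}$. Rescale it to define $W(\mathsf c)$. Then use further auxiliary randomness to sample $W$ on $\mathsf c$ given its total mass. Distinct cells are independent, so $W$ is a white noise.
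\end{proof}

\subsection{The block estimate}
Set $\kappa:=K^{-2}$. Call a pair $x,y\in\Z^2$ \emph{$m$-reachable} if $|y-x-msv|\le2mR$. By (Q1), $Y_m$ vanishes on all other pairs.

\begin{prop}\label{p:block}
For $1\le m\le n_1$ we have $\|Y_m(x,y)\|_q\le\Con\sg_m^{\kappa/2}(y-x)$. If in addition $m\ge\e^{-1/2}$ and $x,y$ is $m$-reachable, then
\[
\big\|Y_m(x,y)-\sg_m(y-x)\cR(x,y)\big\|_q\le\LO\e^{1/8}\,\sg_m^\kappa(y-x).
\]
\end{prop}

\begin{proof}
Fix an $m$-reachable pair $x,y$, and write $\langle j\rangle:=\min(j,m-j)$.

\smallskip
\noindent\textbf{Step 1: the basic estimate.} Let $\kappa'\in\{0,\kappa/2,\kappa\}$. For $0<j<m$ let
\[
b_j(z):=\sg_j^{\kappa'}(z-x)\,\sg_{m-j}^{\kappa'}(y-z)\big/\sg_m^{\kappa'}(y-x).
\]
This is a Gaussian density with center $x+\frac jm(y-x)$ and variance $\varsigma_j$ comparable to $s\langle j\rangle$. Consecutive centers are at longitudinal distance at least $\ell/2$. Since $\varsigma^{-1/2}e^{-d^2/(2\varsigma)}\le\min(\varsigma^{-1/2},1/|d|)$, we have
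\[
\sum_j\varsigma_j^{1/2}b_j(z)\le\Con(s^{-1/2}+\ell^{-1}\log m)\le\Con s^{-1/2}.
\]
By Cauchy--Schwarz, for any weights $\phi_j\ge0$,
\begin{equation}\label{e:bridge}
\Big\|\sum_j\phi_jb_j\Big\|_{\ell^2}^2\le\Con s^{-1/2}\sum_j\phi_j^2\varsigma_j^{-1/2}\le\frac\Con s\sum_j\phi_j^2\langle j\rangle^{-1/2}.
\end{equation}
Suppose that in \eqref{e:mart} we have $\|\Phi_j(z)\|_q\le\phi_j\sg_j^{\kappa'}(z-x)$ and $\|V_j(z)\|_q\le\beta'\sg^{\kappa'}_{m-j}(y-z)$. As $\ell\le2K^2\sqrt s$, we obtain
\begin{equation}\label{e:basic}
\Big\|\sum_{j,z}\Phi_j(z)V_j(z)\Big\|_q\le\Con k^2K^2\beta'\Big(\sum_j\phi_j^2\langle j\rangle^{-1/2}\Big)^{1/2}\sg_m^{\kappa'}(y-x).
\end{equation}

Apply this to \eqref{e:mild} for each $k$, with $\Phi_j(z)=Y_j(x,z)$ and $V_j(z)=(U_kA_{m-j-k})(z,y)$. The hypotheses hold by (Q1), (Q2) and Proposition \ref{p:llt}, with $\beta'=\Con\beta$ for $k\le2$ and $\beta'=(\Con\beta)^{k-1}$ for $k\ge3$. The terms with $j=0$ contribute $O(\beta)\sg_m^{\kappa'}$ by the triangle inequality. Note that
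\begin{equation}\label{e:contr}
K^2\beta\,n_1^{1/4}\le L^{-1}.
\end{equation}
Taking $\kappa'=\kappa/2$, induction on $m$ proves the first assertion. It also gives
\begin{equation}\label{e:first}
\|Y_m(x,y)-A_m(y-x)\|_q\le\LO\e\,m^{1/4}\,\sg_m^{\kappa/2}(y-x).
\end{equation}

\smallskip
\noindent\textbf{Step 2: reductions.} Let $\Delta$ be the smallest constant that can replace $\LO\e^{1/8}$ in the second assertion, for all allowed $m,x,y$. It is finite by Step 1 and \eqref{e:Rmom}. In the rest of the proof, errors are measured in $L^q$ and divided by $\sg^\kappa_m(y-x)$.

If $|y-x-msv|>K^2\sqrt{ms}$, then $\sg_m$ and $\sg_m^{\kappa/2}$ are at most $e^{-cK^2}\sg_m^\kappa$, so the error is negligible. If $ms\le10u_2$, then \eqref{e:first}, Proposition \ref{p:llt} and \eqref{e:Rmom} bound the error by $\LO\e^{1/8}$. We may therefore assume that $ms>10u_2$ and $|y-x-msv|\le K^2\sqrt{ms}$.

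Let $J:=\{j:s\langle j\rangle\ge u_2\}$. In \eqref{e:mild} we drop the terms with $k\ge3$, at a cost $\LO\e$. We also drop those with $j\notin J$, at a cost $\LO\e(u_2/s)^{1/4}\le\LO\e^{1/8}$. Both bounds come from \eqref{e:basic}. For $j\in J$, $k\le2$ and $U_k(z,z')\not\equiv0$, Proposition \ref{p:llt} with $\kappa/2$ and the smoothness of the Gaussian give
\[
|A_{m-j-k}(y-z')-\sg_{m-j}(y-z)|\le\LO\e\,\sg^\kappa_{m-j}(y-z).
\]
We make this replacement using \eqref{e:basic} with $\beta'=\LO\e\beta$, and we replace $A_m$ by $\sg_m$. Up to an error $\LO\e^{1/8}$, we have shown that $Y_m(x,y)$ equals
\begin{equation}\label{e:red}
\sg_m(y-x)+\sum_{j\in J}\sum_zY_j(x,z)\,\sg_{m-j}(y-z)\,\zeta(z).
\end{equation}

\smallskip
\noindent\textbf{Step 3: freezing on cells.} Let $z^-$ be the midpoint of the left side of the cell containing $z$. Put $\cR^-(z):=\cR(x,z^-)$ if $x_\pl<z^-_\pl<y_\pl$, and $\cR^-(z):=1$ otherwise. This field is adapted, constant on cells, and bounded in $L^q$. We claim that for $j\in J$ and all $z$,
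\[
\|Y_j(x,z)-\sg_j(z-x)\cR^-(z)\|_q\le(\Delta+\Con\e^{1/8})\,\sg_j^\kappa(z-x).
\]
If $|z-x-jsv|>K^2\sqrt{js}$, both terms are negligible multiples of $\sg_j^\kappa$. Otherwise $x,z$ is $j$-reachable and $x_\pl<z_\pl^-<y_\pl$. In that case \eqref{e:holder} and $u_1/u_2=\e^{1/2}$ give $\|\cR(x,z)-\cR^-(z)\|_q\le\Con\e^{1/8}$, and the claim follows from the definition of $\Delta$.

By \eqref{e:basic} and \eqref{e:contr}, up to an error $\frac12\Delta+\Con\e^{1/8}$, the expression \eqref{e:red} equals
\begin{equation}\label{e:frozen}
\sg_m(y-x)\Big[1+\frac1s\sum_z\cR^-(z)\,\mathcal B(z)\,\zeta(z)\Big],\qquad\mathcal B:=s\sum_{j\in J}b_j,
\end{equation}
where now $b_j$ is taken with $\kappa'=0$.

\smallskip
\noindent\textbf{Step 4: the occupation density.} The function $\mathcal B$ is the occupation density of a planar Gaussian bridge, and we compare it with $\pi$ from \eqref{e:mildR}. Put $\Pi(z):=\pi(z^-)$ if $2u_2\le r(z^-)\le r_0-2u_2$, and $\Pi(z):=0$ otherwise. Let $\pi_2$ be $\pi$ with its variance doubled. Since $r_0\le\e^{-6}$, we have $\|\pi_2\|_{L^2}^2\le\Con\e^{-1}\sqrt{r_0}\le\Con\e^{-4}$. We claim that
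\begin{equation}\label{e:Pi}
\|\mathcal B-\Pi\|_{\ell^2}+\|\pi-\Pi\|_{L^2}\le\LO\e^{-2+1/8}.
\end{equation}

Consider first the region where $\min(r,r_0-r)\le3u_2$. There each of $\pi$, $\Pi$ and $\mathcal B$ has squared norm at most $\LO\e^{-1}\sqrt{u_2}=\LO\e^{-4+1/4}$. For $\mathcal B$ this is \eqref{e:bridge}, since only indices with $s\langle j\rangle\le4u_2$ contribute a non-negligible amount.

In the remaining region $\varsigma\ge u_2$. Across a cell, $\varsigma$ changes by a factor $1+O(\e^{1/2})$, and the argument of $\gamma_\varsigma$ changes by $O(\e^{1/4}\sqrt\varsigma)$. So $|\Pi-\pi|\le\Con\e^{1/4}\pi_2$. In $\mathcal B(z)$, only indices with $|jr_0/m-r|\le K\sqrt\varsigma/\e$ contribute a non-negligible amount. For these, $\varsigma_j/\varsigma=1+O(\LO\e^{7/4})$, and the transversal center of $b_j$ is within $\LO\e^{7/4}\sqrt\varsigma$ of the center of $\pi$. The longitudinal factors of the $b_j$ form a Riemann sum with mesh $\ell(1+O(\e))$, and $\ell\le\LO\e^{7/4}\sqrt\varsigma$. Their sum is therefore $\ell^{-1}(1+O(\e))$. Since $s/\ell=1/\e$, we get $|\mathcal B-\pi|\le\Con\e\,\pi_2$, up to a term with negligible $\ell^2$ norm. This proves \eqref{e:Pi}.

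\smallskip
\noindent\textbf{Step 5: passing to white noise.} We make three replacements inside the bracket in \eqref{e:frozen}.

First, replace $\mathcal B$ by $\Pi$. By \eqref{e:mart} and \eqref{e:Pi} this costs $\Con\ell\beta s^{-1}\|\mathcal B-\Pi\|_{\ell^2}\le\LO\e^{1/8}$.

Second, replace $s^{-1}\sum_{z\in\mathsf c}\zeta(z)$ by $\omega W(\mathsf c)$ in every cell. The coefficient $\cR^-\Pi$ is constant on $\mathsf c$ and depends only on earlier columns of cells. The difference is centered, and depends only on $\mathsf c$ and on neighboring cells in the same or the next column. By Lemmas \ref{l:mart} and \ref{l:couple}, the cost is at most $\LO\e^{1/4}s^{-1}\|\Pi\|_{L^2}\le\LO\e^{1/4}$.

The bracket is now $1+\omega\int\cR^-\Pi\,dW$. Third, compare this with \eqref{e:mildR} by the Burkholder--Davis--Gundy inequality. On the support of $\Pi$, \eqref{e:holder} gives $\|\cR(x,z)-\cR^-(z)\|_q\le\LO\e^{1/8}$ when $z$ is within $K\sqrt\varsigma$ of the center of $\pi$. The other points carry negligible weight. So the cost is at most
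\[
\Con\e^2\big(\|\pi-\Pi\|_{L^2}+\LO\e^{1/8}\|\pi_2\|_{L^2}\big)\le\LO\e^{1/8}.
\]

Altogether $\Delta\le\frac12\Delta+\LO\e^{1/8}$, which proves the proposition.
\end{proof}

\section{Proof of the strong approximation}\label{s:proof}

We now chain the blocks. The kernels involved are nonnegative, so uniform relative errors add. Atypical trajectories are removed by first moment bounds.

\begin{proof}[Proof of Theorem \ref{t:main}]
We use the white noise of Lemma \ref{l:couple}. Each of the events below has probability $1-O(t^{-1})$, and we work on their intersection. Tile the plane by lattice squares of side $\lceil t^{1/20}\rceil$, which we call \emph{tiles}.

\smallskip
\noindent\textbf{Step 1: reduction to the local model.} We may assume that $\rho=\rho_L$ on $B(0,2t^2)$, and that the conclusion of Lemma \ref{l:local} holds at every point of this ball. By \eqref{e:hoeff} we may also assume that
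\begin{equation}\label{e:tile}
\sum_{z\in\square}\rho(z)=\big(1+O(\e^{1/4})\big)|\square|\qquad\text{for every tile }\square\subset B(0,2t^2).
\end{equation}
In particular every such tile meets $\cl$, so the points $x',y'$ exist.

By \eqref{e:SY} and Proposition \ref{p:llt}, $\Ex\sS_m\le\Con\sg_m^\kappa$ for all $m$. By Markov's inequality we may assume that
\begin{equation}\label{e:rows}
\sum_{z':\,|z'-z-msv|\ge a\sqrt{ms}}\sS_m(z,z')\le t^7e^{-a^2/4}
\end{equation}
for all $z\in B(0,t^2)$, all $m\le nn_1$, and $a\in\{0,\ K/2,\ t^{4\cc}/4\}$.

Let $\sT_m'$ be the part of $\sT_m$ coming from trajectories that are in $B(0,t^2)$ at all multiples of $s$. In $\sT'_m$, write each factor as $\sS+(\sT-\sS)$ and expand. Use \eqref{e:rows} with $a=0$ for each run of factors $\sS$, and Lemma \ref{l:local} for each other factor. For $z\in\cl\cap B(0,t)$ this gives
\begin{equation}\label{e:TS}
\sum_{z'\in\cl}|\sT'_m(z,z')-\sS_m(z,z')|\le t^7\Big[\big(1+\Con t^7e^{-cK^2}\big)^m-1\Big]\le e^{-cK^2}.
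\end{equation}
By \eqref{e:exit}, the walk from $z$ leaves $B(0,t^2)$ by time $t$ with probability at most $\exp(-t^{3/2}/5)$. At the endpoints in the theorem, the exponential factor in \eqref{e:gauge} is at least $e^{-t}$. Hence, with $m=u/s$,
\begin{equation}\label{e:TS2}
|\sT_m(x',y')-\sS_m(x',y')|\le e^{-cK^2}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: a uniform estimate on blocks.} For $0\le l<n$ and $z,z'\in\R^2$, let
\[
\cR_l(z,z'):=\frac{\cZ(t_l,z_\perp;t_{l+1},z'_\perp)}{\gamma_{t_1}(z'_\perp-z_\perp)},\qquad\mathcal K_l(z,z'):=\sg_{n_1}(z'-z)\,\cR_l(z,z').
\]
Thus $\mathcal K_l(z,z')=\gamma_{t_1}(z'_\pl-z_\pl-\e t_1)\,\cZ(t_l,z_\perp;t_{l+1},z'_\perp)$. Call a pair $z,z'$ \emph{typical} for $l$ if $|z-vt_l|\le L^{30}\e^{-3}$ and $|z'-z-vt_1|\le2K\sqrt{t_1}$.

For a typical pair of lattice points, $\sg^\kappa_{n_1}(z'-z)\le\Con\sg_{n_1}(z'-z)$, because $\kappa K^2=1$. Moving the endpoints by $O(\ell)$ changes $\sg_{n_1}$ by a factor $1+O(\e)$. The times $z_\pl/\e$ and $z'_\pl/\e$ are within $\LO\e^2t_1$ of $t_l$ and $t_{l+1}$. So \eqref{e:SY}, Proposition \ref{p:block} and \eqref{e:holder} give
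\[
\Big\|\frac{\sS_{n_1}(z,z')}{\sg_{n_1}(z'-z)}-\cR_l(z,z')\Big\|_q\le\e^{1/9}.
\]
There are at most $t^5$ such triples $(l,z,z')$. Since $q=10^4$ and $\e\le t^{-1/7}$, we may assume that all these differences are at most $\e^{1/10}$.

Next, $\sigma^2t_1\le L^{-19}$. Apply \eqref{e:Rmom}, \eqref{e:holder} and Kolmogorov's criterion with $q'$ large, depending on $\eta$. We may then assume that $\cR_l\ge\frac12$ on typical pairs, and that $\cR_l$ changes by at most $\e^{1/2}$ when the endpoints move by at most $2t^{1/15}$. Consequently,
\begin{equation}\label{e:unif}
\sS_{n_1}(z,z')=\big(1+O(\e^{1/10})\big)\,\mathcal K_l(\tilde z,\tilde z')
\end{equation}
for all typical lattice pairs $z,z'$ and all real $\tilde z,\tilde z'$ within $2t^{1/15}$ of them.

\smallskip
\noindent\textbf{Step 3: chaining.} Fix $i,j,x,y,x',y'$ as in the theorem, and note that $j-i\ge2$. The quantity $\sS_m(x',y')$ is a sum over lattice points $z_{i+1},\dots,z_{j-1}$ of products of $\sS_{n_1}$ and $\rho$. By Chapman--Kolmogorov,
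\[
\mathcal I(x,y):=\gamma_u(y_\pl-x_\pl-u\e)\,\cZ(t_i,x_\perp;t_j,y_\perp)=\int\prod_{l=i}^{j-1}\mathcal K_l(z_l,z_{l+1})\,dz_{i+1}\cdots dz_{j-1},
\]
where $z_i=x$ and $z_j=y$.

In the sum and in the integral, record the tiles containing $x,z_{i+1},\dots,z_{j-1},y$. Call this sequence \emph{admissible} if each increment of the tile centers is within $K\sqrt{t_1}$ of $vt_1$. Along an admissible sequence all consecutive pairs are typical. By \eqref{e:unif} and \eqref{e:tile}, the admissible parts of the sum and of the integral agree up to a factor
\[
\big(1+O(\e^{1/10})\big)^n=1+O(t^{-1/78}).
\]

The non-admissible part of the sum is at most $e^{-cK^2}$. To see this, use \eqref{e:rows} with $a=K/2$ for one block with a large increment, and with $a=0$ before and after it.

For the integral, the blocks $\cR_l$ are independent with mean one. The supremum of $\cR_l$ as one endpoint ranges over a tile has bounded mean, by Kolmogorov's criterion. So the supremum of the non-admissible part, over $x$ and $y$ in two given tiles, has mean at most $t^{\Con}e^{-cK^2}$. By Markov's inequality, this part is at most $e^{-cK^2}$ for all $i,j,x,y$ simultaneously.

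\smallskip
\noindent\textbf{Step 4: the main term dominates.} Let $\cR^{(\tau)}:=\cZ^1(0,0;\tau,0)/\gamma_\tau(0)$. By \cite[Theorem 1.1]{CG20},
\[
\Pr\big(\log\cR^{(\tau)}\le-\tau/24-a\tau^{1/3}\big)\le\Con e^{-ca^2}\qquad\text{for }\tau\ge1,\ a\ge0.
\]
For $\tau<1$, the variable $\cR^{(\tau)}$ has the law of a conditional expectation of $\cR^{(1)}$, as one sees by rescaling and splitting the noise into two independent parts. Its inverse therefore has bounded mean.

We have $\sigma^2u\le\Con t^{6\cc}$, and the two Gaussian factors in $\mathcal I(x,y)$ are at least $\exp(-\Con t^{9\cc})$. By shear invariance and a union bound, we may assume that $\mathcal I(x,y)\ge\exp(-t^{10\cc})$ whenever $x$ and $y$ are centers of the relevant tiles. By Step 2, the admissible part of the integral changes by at most a factor $2$ as $x$ and $y$ move within their tiles. So $\mathcal I(x,y)\ge\frac14\exp(-t^{10\cc})$ for all $x,y$.

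Since $K\ge t^{14\cc}$, all the additive errors $e^{-cK^2}$ are negligible compared with $\mathcal I(x,y)$. Together with \eqref{e:TS2}, this gives $\sT_m(x',y')=(1+O(t^{-1/78}))\,\mathcal I(x,y)$. Finally $|\lambda|\,t^{1/15}\le t^{-1/11}$, so \eqref{e:gauge} yields \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:cross} and \ref{t:DL}]
By Theorem \ref{t:main} and scaling, $\mathfrak h_t$ can be coupled with $\log\cR^{(T)}$ so that their difference is $O(t^{-1/80})$ with probability tending to one. This error is $o(T^{1/4})$, because $T\ge ct^{-6\cc}$. Theorem \ref{t:cross}(b) follows at once. For (a) and (c) we use \cite{ACQ11}. There it is shown that $(\pi T/4)^{-1/4}\log\cR^{(T)}$ converges to a standard Gaussian as $T\to0$, and that $(2/T)^{1/3}(\log\cR^{(T)}+T/24)$ converges to the GUE Tracy--Widom law as $T\to\infty$.

For Theorem \ref{t:DL}, note that $T^{2/3}/\sigma=T^{1/6}\sqrt t\le\Con t^{1/2+\cc}$. So \eqref{e:main} applies uniformly on compact sets. Up to a uniformly small error, $\mathcal L_t$ is therefore distributed as
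\[
\Big(\frac2T\Big)^{1/3}\Big[\log\cZ^1\big(Tr,\,2^{1/3}T^{2/3}a;\,Tr',\,2^{1/3}T^{2/3}b\big)+\frac{T(r'-r)}{24}\Big],
\]
with $r$ and $r'$ rounded down to multiples of $1/n$. Without the rounding, this field converges in law to the directed landscape, uniformly on compact sets, by Wu's theorem \cite{Wu23}. The limit is continuous and $n\to\infty$, so the rounding has no effect.
\end{proof}

\section{The rightmost particle}\label{s:max}

In this section we sum \eqref{e:main} over a half-plane to obtain the quenched tail probability, and deduce Theorem \ref{t:max}.

\begin{proof}[Proof of Theorem \ref{t:max}]
Here $v=\e e_1$. By Proposition \ref{p:llt}, $\lambda=\lambda_1e_1$ with $\lambda_1=\e(1+O(\e^{1/2}))$. For a deterministic $w=w(t)$ with $|w|\le\Con t^{6\cc}$, let
\[
\mathcal P(w):=\mP_{[0]}\big(X_t\cdot e_1>\e t+w/\e\big),\qquad\Xi:=\int_\R\cZ(0,0;t,b)\,db .
\]
The variable $\Xi$ has the law of $\int\cZ^1(0,0;T,b)\,db$, which by time reversal is the law of the flat solution of \eqref{she} at time $T$. As $T\to\infty$, the convergence of the KPZ equation to the KPZ fixed point \cite{QS23,Vir20} shows that $(2/T)^{1/3}(\log\Xi+T/24)$ converges in law to the maximum of the parabolic Airy$_2$ process. By \cite{Joh03}, this maximum is $2^{-2/3}$ times a GOE Tracy--Widom variable. In both cases of the theorem, $\Xi\ge\exp(-t^{7\cc})$ with probability tending to one.

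We claim that, in probability,
\begin{equation}\label{e:tail}
N\mathcal P(w)=(1+o(1))\,e^{-w}\,\Xi .
\end{equation}
Write $\mathcal P(w)=\sum_y\rho(y)\,\theta p_t([0],y)$, summed over the half-plane. Let $\Lambda$ be the square of side $t^{1/2+4\cc}$ centered at $vt$.

The points outside $\Lambda$ are controlled by \eqref{e:gauge}, \eqref{e:TS}, and \eqref{e:rows} with $a=t^{4\cc}/4$, together with the bound on leaving $B(0,t^2)$. They contribute at most $e^{-tI}\exp(-ct^{8\cc})$.

Inside $\Lambda$ we use \eqref{e:main} and \eqref{e:tile} to replace the sum by an integral. Tiles are much smaller than $1/\e$, so those meeting the boundary of the half-plane contribute a vanishing fraction. By Markov's inequality, the part of $\Xi$ with $|b|>\frac12t^{1/2+4\cc}$ is at most $\exp(-ct^{8\cc})$ with probability tending to one. Since $(1+|w|)/\e=o(\sqrt t)$, we get
\[
\mathcal P(w)=(1+o(1))\,e^{-tI}\,\Xi\int_{w/\e}^\infty e^{-\lambda_1a}\gamma_t(a)\,da=(1+o(1))\,\frac{e^{-tI-\lambda_1w/\e}}{\lambda_1\sqrt{2\pi t}}\,\Xi .
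\]
As $\lambda_1w/\e=w+o(1)$, this is \eqref{e:tail}.

The walks are independent given $\cl$, so $\Pr(\mathfrak m_t\le w)=\Ex[(1-\mathcal P(w))^N]$. In case (a), take $w$ fixed. By \eqref{e:tail} and bounded convergence, this probability equals $\Ex[\exp(-e^{-w}\Xi)]+o(1)$, which gives the stated limit. In case (b), take $w=-T/24+\frac12aT^{1/3}$. By \eqref{e:tail}, up to an event of vanishing probability, $N\mathcal P(w)$ tends to $0$ or to $\infty$ according to whether $2T^{-1/3}(\log\Xi+T/24)$ is below or above $a$. Hence $\Pr(\mathfrak m_t\le w)$ converges to the GOE Tracy--Widom distribution function at $a$.
\end{proof}

\end{document}
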